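\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\pr}{\mathrm{pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Smith theory and periodic maps of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1941 P.~Smith showed that a homeomorphism of $\bR^n$ of prime power period has a fixed point. For every other period, maps without fixed points have been known since 2002 in all dimensions $n\geq 7$. They do not exist for $n\leq 4$. We settle dimensions five and six: a fixed point free homeomorphism of period $m$ exists if and only if $m$ has at least three distinct prime factors. In particular $\bR^5$ has a diffeomorphism of period $30$ without fixed points. The fixed point theorem for two primes comes from localizing an equivariant signature at the fixed set of a wild $\bZ/p$-action.
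\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A periodic affine map of $\bR^n$ fixes the barycenter of any orbit. Whether a periodic homeomorphism must also have a fixed point is an old question of P.~Smith, recorded in Eilenberg's problem list \cite{E}. The basic positive result is the following.

\begin{theorem}[Smith 1941, \cite{S1}]
\label{thm:smith}
A homeomorphism of $\bR^n$ whose period is a prime power has a fixed point.
\end{theorem}

Conner and Floyd \cite{CF1} discovered that the hypothesis on the period is needed. Kister \cite{K} gave smooth examples in dimension eight, and the dimension was later lowered by one.

\begin{theorem}[Haynes--Kwasik--Mast--Schultz 2002, \cite{HKMS}]
\label{thm:hkms}
If $m>1$ is not a prime power, then $\bR^7$ has a diffeomorphism of period $m$ without fixed points.
\end{theorem}

The positive results in low dimensions also go back to Smith \cite{S1,S2}. For $n\leq 4$ every periodic homeomorphism has a fixed point. For $n\leq 6$ so does every \emph{differentiable} map whose period is a product of two primes. To our knowledge, in dimensions five and six no periodic map without fixed points was known, and nothing beyond Theorem \ref{thm:smith} was known for arbitrary homeomorphisms. In this paper we answer Smith's question for every dimension and every period.

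\begin{theorem}
\label{thm:main}
Let $\omega(m)$ be the number of distinct primes dividing $m$. There is a homeomorphism of $\bR^n$ of period $m$ without fixed points if and only if
$$\omega(m)\geq 3 \text{ and } n\geq 5, \qquad\text{or}\qquad \omega(m)=2 \text{ and } n\geq 7.$$
In these cases it can be taken to be a diffeomorphism.
\end{theorem}

The new assertions are those for $n=5,6$: existence when $\omega(m)\geq 3$, and nonexistence when $\omega(m)=2$. Thus the least dimension is five. In particular, the restriction on the period in Smith's differentiable result cannot be dropped.

Both assertions concern fixed sets of codimension two. If an element of odd prime order fixes a set of dimension at most two, that set is a point, a line or a plane, and the whole cyclic group has a fixed point in it. Since the codimension is even, for $n\leq 6$ the only other possibility is codimension two.

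\subsection{Invariant cells in a linear sphere}

Our examples are restrictions of rotations to open subsets of a sphere. Write $\mu_m$ for the group of $m$th roots of unity.

\begin{theorem}
\label{thm:cell}
Let $r\geq 3$, and let $m_1,\ldots,m_r\geq 2$ be integers of which any $r-1$ have greatest common divisor $1$. Let $\Gamma=\mu_{m_1}\times\cdots\times\mu_{m_r}$ act on $S^{2r-1}\subset\bC^r$ by diagonal matrices. Then $S^{2r-1}$ has a $\Gamma$-invariant open subset diffeomorphic to $\bR^{2r-1}$.
\end{theorem}

For instance, the rotation $\mathrm{diag}(-1,e^{2\pi i/3},e^{2\pi i/5})$ has no fixed point on $S^5$, but it preserves a copy of $\bR^5$.

As in \cite{CF1,K,HKMS}, we iterate an equivariant self-map that is null-homotopic. Here it is a self-map of the join of the finite sets $\mu_{m_i}$, and Euclidean space appears as the complement of a limit of embedded copies of this join. The difficulty is that a $2$-cell in general position meets a fixed set of codimension two, which ruins an equivariant embedding. We avoid this by working throughout with maps that multiply each coordinate by a nonvanishing function.

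\subsection{Signatures and fixed sets of codimension two}

If a smooth periodic map of $\bR^n$ of odd prime period fixes a submanifold of codimension two, linking numbers provide an equivariant angle function on the complement. For a homeomorphism the fixed set is only a cohomology manifold mod $p$, and Smith theory provides only mod $p$ linking numbers. We show that they lift to the integers.

\begin{theorem}
\label{thm:angle}
Let $\tau$ be a homeomorphism of $\bR^n$ of odd prime period $p$, and let $U$ be the complement of its fixed set. Suppose that $U$ has the $\bF_p$-homology of a circle. Then there is a continuous map $\psi:U\to S^1$ with
$$\psi(\tau x)=e^{2\pi i/p}\,\psi(x).$$
\end{theorem}

To see where an integer can come from, consider a smooth $\bZ/p$-action on a closed surface. Its equivariant signature is a weighted count of its fixed points. So for a smooth action on an $n$-manifold with an invariant map to $S^{n-2}$, the equivariant signature of a fiber measures the degree of the map on the fixed set. A wild action need not have any fiber that is a surface. Nevertheless the signature of a fiber can be defined cohomologically, and we prove that it localizes at the fixed set.

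\begin{remark}
The definition combines Novikov's signature of a codimension one cycle \cite{N} with Gromov's use of flat bundles over products of surfaces \cite{G}. Both were introduced to study the topological invariance of Pontryagin classes. Discarding free actions by bordism is the method of \cite{CF2}. We recall the idea of playing an integral signature against infinite divisibility from recent work of OpenAI on the Hilbert--Smith conjecture; no result of that work is used.
\end{remark}

\subsection{Notation and conventions}

A map has period $m$ if its order is exactly $m$. Manifolds are second countable topological manifolds, and actions are only assumed to be continuous. Cohomology is sheaf (equivalently \v Cech) cohomology. A map is \emph{invariant} if it is constant on orbits. We write $-N$ for $N$ with the opposite orientation, and $aN$ for the disjoint union of $a$ copies of $N$.

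\section{Rotations and invariant cells}

In this section we prove Theorem \ref{thm:cell}, and keep its notation. Put $S=S^{2r-1}$ and
\begin{align*}
K&=\{z\in S \mid z_i^{m_i}\in[0,\infty)\text{ for all } i\},\\
\Delta&=\{z\in S\mid z_i\in[0,\infty)\text{ for all } i\}.
\end{align*}
Then $K$ is the join of the sets $\mu_{m_i}$, and the simplex $\Delta$ meets each $\Gamma$-orbit in $K$ exactly once.

For a nonempty $I\subset\{1,\ldots,r\}$, let $K_I$ and $\Delta_I$ be the subsets where $z_j=0$ for all $j\notin I$. The complex $K_I$ has dimension $|I|-1$ and is $(|I|-2)$-connected. It is the fixed set in $K$ of the stabilizer of an interior point of $\Delta_I$. Hence an equivariant map $K\to K$ is the same as a map $\Delta\to K$ carrying each $\Delta_I$ into $K_I$.

\subsection{A null-homotopic equivariant map}

\begin{proposition}
\label{prop:null}
There is a $\Gamma$-equivariant map $f:K\to K$ that is null-homotopic as a map of spaces.
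\end{proposition}

\begin{proof}
Let $N_j\in\bZ[\Gamma]$ be the sum of the elements of the $j$th factor $\mu_{m_j}$. For each $i$ choose integers $u_{ij}$ with $\sum_{j\neq i}u_{ij}m_j=1$, and put
$$E_i=\sum_{j\neq i}u_{ij}N_j,\qquad a=1-\prod_{i=1}^r(1-E_i).$$
Multiplication by $a$ is an equivariant endomorphism of the simplicial chain complex of $K$. The element $E_i$ acts as the identity on the vertices of $K_{\{i\}}$, so $a$ is the identity on $0$-chains. The group $H_{r-1}(K)$ is the tensor product of the augmentation ideals of the rings $\bZ[\mu_{m_j}]$, and is killed by each $N_j$. Since $a$ lies in the ideal generated by the $N_j$, it kills $H_{r-1}(K)$.

We realize $a$ by a cellular map, by induction on the faces of $\Delta$. Let $f$ be the identity on vertices. Suppose that $|I|\geq 2$ and that $f$ is defined, and induces $a$, on the proper faces of $\Delta_I$. By the connectivity of $K_I$ it extends to a map $\Delta_I\to K_I$. The chain $a[\Delta_I]-f_*[\Delta_I]$ is a cycle of $K_I$. The Hurewicz map $\pi_{|I|-1}(K_I)\to H_{|I|-1}(K_I)$ is onto, so we can change the extension in the interior of $\Delta_I$ to make this cycle zero.

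The resulting equivariant map is zero on $H_{r-1}(K)$. As $K$ is homotopy equivalent to a wedge of spheres of dimension $r-1\geq 2$, the map is null-homotopic.
\end{proof}

\begin{example}
For $(m_1,m_2,m_3)=(2,3,5)$ one can take $E_1=2N_2-N_3$, $E_2=N_3-2N_1$ and $E_3=N_2-N_1$.
\end{example}

\subsection{Multiplicative maps}

\begin{definition}
A map $S\to S$ is \emph{multiplicative} if it has the form
$$\phi_\theta(z)=\frac{(z_1e^{\theta_1(z)},\ldots,z_re^{\theta_r(z)})}{\|(z_1e^{\theta_1(z)},\ldots,z_re^{\theta_r(z)})\|}$$
for a continuous $\Gamma$-invariant function $\theta:S\to\bC^r$.
\end{definition}

A multiplicative map is equivariant. It does not change the set of nonzero coordinates of a point, so it does not change stabilizers. Multiplicative maps are closed under composition, since $\phi_{\theta'}\circ\phi_\theta=\phi_{\theta+\theta'\circ\phi_\theta}$.

\begin{lemma}
\label{lem:approx}
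Every equivariant map $f:K\to K$ is a uniform limit of restrictions to $K$ of multiplicative maps.
\end{lemma}

\begin{proof}
The coordinate $f_i$ takes values in a finite union of rays from $0$ in $\bC$. By equivariance it vanishes where $z_i=0$. Choose $c_i\in\bC$ such that $-c_i$ lies on none of these rays. For $\eta>0$ the function
$$\frac{f_i(z)+\eta c_i}{\max(z_i,\eta)}$$
has no zero on $\Delta$, so it has a continuous logarithm $\theta_i$ there. Extend $\theta$ to $S$ by $\theta(z)=\theta(|z_1|,\ldots,|z_r|)$. On $\Delta$ we have
$$z_ie^{\theta_i(z)}=(f_i(z)+\eta c_i)\min(1,z_i/\eta).$$
This tends uniformly to $f_i$ as $\eta\to 0$, because $f_i$ is uniformly small where $z_i\leq\eta$. So $\phi_\theta\to f$ uniformly on $\Delta$, and by equivariance on $K$.
\end{proof}

\begin{lemma}
\label{lem:inj}
Every multiplicative map is a uniform limit of smooth multiplicative maps that are injective on $K$.
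\end{lemma}

\begin{proof}
After approximating $\theta$ and averaging over $\Gamma$, we may assume that $\theta$ is smooth. Put $v(z)=(|z_1|^2,\ldots,|z_r|^2)$. For a complex $r\times r$ matrix $A$, let $\phi^A$ be the multiplicative map defined by $\theta+Av$. We show that $\phi^A$ is injective on $K$ for almost all $A$.

Suppose that $\phi^A(x)=\phi^A(\gamma y)$ with $x,y\in\Delta$ and $\gamma\in\Gamma$. Then $x$ and $y$ lie in the interior of the same face $\Delta_I$. If $x=y$, then $\gamma$ fixes $\phi^A(x)$, hence fixes $x$, and so $\gamma y=x$.

It remains to exclude $x\neq y$. The points of $S$ whose nonzero coordinates are indexed by $I$ form a Lie group $(\bC^*)^I/\bR_{>0}$ of dimension $2|I|-1$. On the set of triples with $x\neq y$ in the interior of $\Delta_I$, the map
$$(A,x,y)\mapsto \phi^A(x)\,\phi^A(y)^{-1}$$
to this group is a submersion, because $A(v(x)-v(y))$ can be varied arbitrarily in $\bC^r$. The pairs $(x,y)$ form a manifold of dimension $2|I|-2$. So for each $I$ and $\gamma$, the solutions $(A,x,y)$ form a manifold of dimension one less than that of the space of matrices. Its image in that space has measure zero.
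\end{proof}

\subsection{Proof of Theorem \ref{thm:cell}}

Choose smooth maps $\beta_1,\beta_2,\ldots:D^2\to S$ that are dense among all continuous maps. Starting from $\phi_0=\mathrm{id}$ and $O_0=S$, we construct multiplicative maps $\phi_k$ and invariant open sets $O_k\supset\phi_k(K)$ such that for $k\geq 1$:
\begin{enumerate}
\item $\overline{O_k}\subset O_{k-1}$, and this inclusion is null-homotopic;
\item some map $D^2\to S$ within distance $1/k$ of $\beta_k$ misses $O_k$.
\end{enumerate}

Let $f$ be the map of Proposition \ref{prop:null}. Then $\phi_{k-1}\circ f:K\to O_{k-1}$ is null-homotopic. By Lemmas \ref{lem:approx} and \ref{lem:inj}, it can be approximated on $K$ by a smooth multiplicative map $\phi_k$ that is injective on $K$. If the approximation is close enough, $\phi_k|_K$ is also a null-homotopic map into $O_{k-1}$. By injectivity, the inclusion of the compact set $\phi_k(K)$ in $O_{k-1}$ is null-homotopic. Since $O_{k-1}$ is an absolute neighborhood retract, the same holds for a neighborhood of $\phi_k(K)$.

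The set $\phi_k(K)$ is a finite union of smooth images of $(r-1)$-simplices, and $2+(r-1)<2r-1$. So a generic small rotation of $\beta_k$ misses it. A sufficiently small metric neighborhood $O_k$ of $\phi_k(K)$ now satisfies (1) and (2).

Let $X=\bigcap_k O_k$, a nonempty compact invariant set, and let $M=S-X$. By (1), $X$ has the cohomology of a point, so $M$ is acyclic by Alexander duality. By (2), every map $D^2\to S$ is a uniform limit of maps that miss $X$. Consequently, if $O\subset S$ is open, a loop in $O-X$ that contracts in $O$ also contracts in $O-X$. Indeed, we approximate a contracting disk so closely that the new boundary is homotopic to the loop in $O-X$.

Taking $O=S$ shows that $M$ is simply connected, hence contractible. Taking $O=O_{k-1}$ shows that every loop in $O_k-X$ contracts in $O_{k-1}-X$. These sets form a basis of neighborhoods of infinity in $M$, so $M$ is simply connected at infinity. A contractible open manifold of dimension at least five with this property is homeomorphic to Euclidean space \cite{Si}, and Euclidean space of such a dimension has only one smooth structure \cite{St}. Hence $M$ is diffeomorphic to $\bR^{2r-1}$. \qed

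\section{Smith theory for signatures}
\label{sec:sign}

In this section $p$ is an odd prime, $\zeta=e^{2\pi i/p}$, and $C$ is a group of order $p$ with generator $\tau$. A \emph{$C$-manifold} is an oriented manifold with an orientation-preserving action of $C$. It is a $C$-manifold \emph{over} $Y$ if it has an invariant map to $Y$. We fix an odd integer $n=2j+1\geq 7$, and put
$$d=n-2,\qquad \nu=p^{n+1}.$$

We use two standard consequences of topological transversality (\cite[Essay III]{KS}, \cite{Q}).
\begin{itemize}
\item A continuous real function with compact zero set on a manifold without boundary can be changed on a compact set so as to be \emph{transverse}. This means that its zero set is a closed manifold $H$, with a neighborhood $H\times(-\epsilon,\epsilon)$ on which the function is the second coordinate.
\item Oriented topological bordism $\Omega_*$ is a homology theory, with $\Omega_0=\bZ$ and $\Omega_1=0$.
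\end{itemize}
By passing to the quotient, the first statement also holds equivariantly for \emph{free} actions. We never apply it near a fixed point.

\subsection{Free actions}

The bordism group of closed free $i$-dimensional $C$-manifolds over $Y$ is $\Omega_i(Y\times BC)$.

\begin{lemma}
\label{lem:torsion}
Let $H$ be a closed free $C$-manifold of dimension $i\leq n$ over a finite complex $Y$.
\begin{enumerate}
\item The manifolds $p^nH$ and $p^n(C\times(H/C))$ are freely bordant over $Y$.
\item If $H$ bounds over $Y$ after forgetting the action, then $\nu H$ bounds a free $C$-manifold over $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $[H]-[C\times(H/C)]$ lies in the kernel of the split surjection $\Omega_i(Y\times BC)\to\Omega_i(Y)$. By the Atiyah--Hirzebruch spectral sequence, this kernel is filtered by subquotients of $H_a(BC;\Omega_{i-a}(Y))$ for $1\leq a\leq i$. Each of these groups is killed by $p$, which proves (1). Under the hypothesis of (2), forgetting the action in (1) gives $\nu[H/C]=0$ in $\Omega_i(Y)$. Hence $\nu[H]=\nu[C\times(H/C)]=0$.
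\end{proof}

\subsection{Twisted signatures}

Let $E$ be a complex representation of $C$ with an invariant Hermitian form of finite rank. Write $\sigma(E)$ for the signature of the $\zeta$-eigenspace of $\tau$ minus the signature of the $1$-eigenspace.

A Fuchsian representation into $\mathrm{SL}_2(\bR)\cong\mathrm{SU}(1,1)$ gives a local system with a nondegenerate Hermitian form on a surface of genus two. The associated real plane bundle has Euler number $\pm1$, and by Meyer's signature formula \cite{M} the form on twisted $H^1$ has signature $\pm4$. Let $B$ be the product of $j-1$ such surfaces, and let $\cL$ be the exterior tensor product of these local systems. Then $\dim B=d-1$, and the twisted signature of $B$ is
$$\kappa=\pm4^{j-1}.$$
All that matters is that $\kappa$ is prime to $p$.

If $H$ is a closed $2j$-dimensional $C$-manifold over $B$, then $H^j(H;\cL)$ carries the Hermitian form $i^j\langle x\cup\bar y,[H]\rangle$. Put $\sigma(H)=\sigma(H^j(H;\cL))$. If $H$ bounds a compact $C$-manifold over $B$, the image of the restriction map is an invariant Lagrangian subspace, so $\sigma(H)=0$. We also have $\sigma(C\times H')=0$, because all the eigenspaces are then isometric. Lemma \ref{lem:torsion}(1) therefore gives
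\begin{equation}
\label{eq:free}
\sigma(H)=0\quad\text{if $C$ acts freely on $H$.}
\end{equation}

\subsection{Bands}

We now extend $\sigma$ to hypersurfaces that need not be manifolds. In this subsection cohomology has coefficients in the pullback of $\cL$ unless others are indicated.

\begin{definition}
A \emph{band} is an $n$-dimensional $C$-manifold $Z$ without boundary, with invariant maps $b:Z\to B$ and $\rho:Z\to\bR$ such that $\rho^{-1}(0)$ is compact. Let $e\in H^1_c(Z;\bZ)$ be the coboundary of the function on $Z-\rho^{-1}(0)$ that is $1$ where $\rho>0$ and $0$ where $\rho<0$. Give $H^j(Z)$ the Hermitian form
$$(x,y)=i^j\langle x\cup\bar y\cup e,[Z]\rangle,$$
and put $s(Z)=\sigma(H^j(Z))$.
\end{definition}

The form has finite rank. Indeed, it factors through restriction to a relatively compact neighborhood of $\rho^{-1}(0)$, and the inclusion of that neighborhood factors up to homotopy through a finite complex. The integer $s(Z)$ is unchanged by an invariant homotopy of $b$, and it depends only on the sign of $\rho$ outside a compact set. The next result is an equivariant form of Novikov's lemma \cite{N}, proved without an invariant hypersurface.

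\begin{proposition}
\label{prop:restrict}
If $Z'\subset Z$ is an invariant open set containing $\rho^{-1}(0)$, then $s(Z')=s(Z)$.
\end{proposition}

\begin{proof}
For an open set $O\supset\rho^{-1}(0)$, let $O_+$ and $O_-$ be the parts where $\rho>0$ and $\rho<0$. For $x\in H^j(O_+)$, let $\partial x\in H^{j+1}_c(O)$ be the coboundary of $(x,0)\in H^j(O_+\sqcup O_-)$. If $x$ is the restriction of a class on $O$, then $\partial x=\pm x\cup e$. Poincar\'e duality and the exact sequences of the pairs $(O,O-L)$ give the following criterion:
\begin{itemize}
\item[($*$)] $\partial x$ pairs to zero with all of $H^j(O)$ if and only if there are a compact set $L\subset O$ and a class $w\in H^j(O)$ that restricts to $x$ on $O_+-L$ and to $0$ on $O_--L$.
\end{itemize}

Put $Z_1=Z'\cup Z_-$ and $Z_2=Z'\cup Z_+$, and let $A_i\subset H^j(Z')$ be the image of $H^j(Z_i)$. By Mayer--Vietoris, the image of $H^j(Z)$ in $H^j(Z')$ is $A_1\cap A_2$. The form on $H^j(Z)$ is the pullback of the form on $H^j(Z')$.

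Let $R$ be the radical of $H^j(Z')$. Let $R_+$ (resp.\ $R_-$) consist of the classes that vanish on $Z'_--L$ (resp.\ $Z'_+-L$) for some compact $L\subset Z'$. By ($*$) with $O=Z'$, we have $R=R_++R_-$. Gluing with the zero class by Mayer--Vietoris gives $R_+\subset A_1$ and $R_-\subset A_2$.

Let $\bar A_i$ be the image of $A_i$ in the finite-dimensional nondegenerate space $E=H^j(Z')/R$. Suppose $a_1-a_2=r_++r_-$ with $a_i\in A_i$ and $r_\pm\in R_\pm$. Then $a_1-r_+=a_2+r_-$ lies in $A_1\cap A_2$. So the image of $H^j(Z)$ in $E$ is exactly $T=\bar A_1\cap\bar A_2$.

Next suppose that $x\in H^j(Z')$ is orthogonal to $A_1$. Apply ($*$) with $O=Z_1$, for which $O_+=Z'_+$. We get a compact $L\subset Z_1$ and a class $w\in H^j(Z_1)$ that agrees with $x$ on $Z'_+-L$. The set $L\cap\{\rho\geq0\}$ is a compact subset of $Z'$, so $x-w|_{Z'}\in R_-$. Thus $\bar A_1^\perp\subset\bar A_1$, that is, $\bar A_1^\perp$ is isotropic. By symmetry so is $\bar A_2^\perp$.

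All these subspaces are $C$-invariant, so we can work in one eigenspace at a time. There $\sign E=\sign T+\sign T^\perp$, as for any subspace of a nondegenerate Hermitian space. Now $T^\perp=\bar A_1^\perp+\bar A_2^\perp$ is a sum of two isotropic subspaces. Its signature is zero, because $(x_1,x_2)\mapsto(x_1,-x_2)$ changes the sign of the form pulled back to their direct sum. Hence $s(Z')=\sigma(E)=\sigma(T)=s(Z)$.
\end{proof}

\subsection{Maps to a sphere}

The product of a closed orientable surface with $\bR$ embeds in $\bR^3$. By induction, $B\times\bR$ embeds in $\bR^d$ as an open set. Fix such an embedding, and regard $\bR^d$ as the complement of the base point in $S^d$.

\begin{definition}
Let $W$ be a closed $n$-dimensional $C$-manifold and $f:W\to S^d$ an invariant map. Then $f^{-1}(B\times\bR)$ is a band with $(b,\rho)=f$, and $\rho$ is proper. Put $s(W,f)=s(f^{-1}(B\times\bR))$.
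\end{definition}

\begin{proposition}
\label{prop:basic}
The integer $s(W,f)$ is unchanged by an invariant homotopy of $f$. It is zero if $C$ acts freely on $W$.
\end{proposition}

\begin{proof}
It suffices to compare $f$ with a nearby invariant map $f'$. Let $Z'=f^{-1}(B\times(-2,2))$. If $f'$ is close enough to $f$, then $Z'$ contains $f'^{-1}(B\times0)$, and $f'$ restricts to a map $(b',\rho'):Z'\to B\times\bR$ with $|\rho'-\rho|<1$. Moreover $b'$ is invariantly homotopic to $b$ along short geodesics. So the two band structures on $Z'$ have the same $s$, and Proposition \ref{prop:restrict} gives $s(W,f)=s(W,f')$.

If the action is free, make $\rho$ equivariantly transverse, with zero set $H$. By Proposition \ref{prop:restrict} we have $s(W,f)=s(H\times(-\epsilon,\epsilon))=\pm\sigma(H)$. This vanishes by \eqref{eq:free}.
\end{proof}

\begin{example}
\label{ex:fermat}
Let $Y$ be the projective Fermat curve $x^p+y^p=1$, with $\tau(x,y)=(x,\zeta y)$. There are $p$ fixed points. Near each of them the action is the rotation of a disk $D\subset\bC$ by $\zeta$. The forms $x^{u-1}y^{v-p}dx$ with $u,v\geq1$ and $u+v\leq p-1$ are a basis of the holomorphic differentials, and have eigenvalues $\zeta^v$. So the $\zeta$-eigenspace of $H^1(Y;\bC)$ is definite of dimension $p-2$, and the $1$-eigenspace is zero. By the K\"unneth formula,
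$$s(Y\times S^d,\pr)=\pm\sigma(Y\times B)=\pm\kappa(p-2),$$
which is prime to $p$.
\end{example}

\subsection{Localization}

\begin{theorem}
\label{thm:local}
The integer $s(W,f)$ depends only on the germ of $(W,f)$ along the fixed set. That is, $s(W,f)=s(W',f')$ whenever there is an orientation-preserving equivariant homeomorphism between neighborhoods of $W^C$ and $W'^C$ that carries $f$ to $f'$.
\end{theorem}

\begin{proof}
Identify the two neighborhoods. By transversality in the free part, we can write
$$W=N\cup(H\times[0,1])\cup V,\qquad W'=N\cup(H\times[0,1])\cup V'.$$
Here $N$, $V$ and $V'$ are compact $C$-manifolds with boundary $H$, the action is free on $H$, $V$ and $V'$, and $f=f'$ on $N\cup(H\times[0,1])$. After invariant homotopies, both maps are independent of the second coordinate on $H\times[0,1]$.

Let $P=N\sqcup V\sqcup(-V)\sqcup V'$, so that $\partial P=H\times\{\text{four points}\}$. There are two ways to join the four points by a pair of arcs compatibly with orientations. Call the resulting $1$-manifolds $J_0$ and $J_1$. The closed manifolds $W_i=P\cup(H\times J_i)$ over $S^d$ are
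$$W_0=W\sqcup(-V\cup V'),\qquad W_1=W'\sqcup(-V\cup V).$$
The second summands are free. By Proposition \ref{prop:basic}, it is enough to show that $W_0$ and $W_1$ have the same $s$.

Let $P^\circ$ and $H^\circ$ be the preimages of $B\times\bR$ in $P$ and $H$. Make $\rho$ equivariantly transverse on $H^\circ$, and extend this to a compactly supported invariant change of $\rho$ on $P^\circ$. This does not affect $s$.

Let $\Sigma$ be the saddle cobordism from $J_0$ to $J_1$. It is an oriented surface with boundary $\{\text{four points}\}\times\bR$ and a proper height function $h:\Sigma\to\bR$. The function $h$ is a product projection with fiber $J_0$ over $(-\infty,0)$, and with fiber $J_1$ over $(0,\infty)$. Form
$$Z=P^\circ\cup\{(x,y)\in H^\circ\times\Sigma\mid\rho(x)=h(y)\}.$$
The fiber product is an oriented manifold with boundary $H^\circ\times\{\text{four points}\}$, because $h$ is a projection away from level $0$ and $\rho|_{H^\circ}$ is a projection near level $0$. So $Z$ is a band on which $\rho$ is proper. Where $\rho<0$ it agrees with the band of $W_0$, and where $\rho>0$ it agrees with the band of $W_1$.

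By properness, replacing $\rho$ by $\rho+1$ or $\rho-1$ does not change $s$ on any of these three bands. Proposition \ref{prop:restrict}, applied with $\rho+1$, identifies $s(Z)$ with the invariant of $W_0$. Applied with $\rho-1$, it identifies $s(Z)$ with the invariant of $W_1$.
\end{proof}

\begin{definition}
Let $N$ be a compact $n$-dimensional $C$-manifold with free action on $\partial N$, and let $g:N\to S^d$ be invariant. By Lemma \ref{lem:torsion}(2), $\nu\,\partial N$ bounds a free $C$-manifold $V$ over $S^d$. Let $\lambda(N,g)\in\bZ$ be the invariant $s$ of the closed manifold $\nu N\cup(-V)$ over $S^d$. By Theorem \ref{thm:local} it does not depend on $V$.
\end{definition}

\begin{proposition}
\label{prop:lambda}
The invariant $\lambda$ has the following properties.
\begin{enumerate}
\item It depends only on the germ of $(N,g)$ along $N^C$. It is additive under disjoint unions, unchanged by invariant homotopies, and zero for the constant map to the base point.
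\item If $\partial N$ itself bounds a free $C$-manifold over $S^d$, then $\nu$ divides $\lambda(N,g)$.
\item Let $g:N\to S^d\vee S^d$ be invariant. Let $q_1,q_2,\nabla:S^d\vee S^d\to S^d$ be the two projections and the folding map. Then
$$\lambda(N,\nabla g)=\lambda(N,q_1g)+\lambda(N,q_2g).$$
\item For the disk $D$ of Example \ref{ex:fermat}, $\lambda(D\times S^d,\pr)=\pm\kappa(p-2)\nu/p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Theorem \ref{thm:local} and Proposition \ref{prop:basic}: a homotopy extends over $V$ by an equivariant collar, and a constant map extends constantly. In (2), we may take $V$ to be $\nu$ copies of one filling. For (3), use Lemma \ref{lem:torsion}(2) to choose $V$ over $S^d\vee S^d$. Since $B\times\bR$ misses the base point, the band of $\nabla g$ is then the disjoint union of the bands of $q_1g$ and $q_2g$. Finally, (1) and Example \ref{ex:fermat} give
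$$p\,\lambda(D\times S^d,\pr)=\lambda(Y\times S^d,\pr)=\pm\nu\kappa(p-2),$$
which is (4).
\end{proof}

\section{Fixed sets of codimension two}

\subsection{Proof of Theorem \ref{thm:angle}}

Multiplying by a Euclidean space with trivial action, we may assume that $n$ is odd and at least $7$. We use the notation of Section \ref{sec:sign}. Extend the action of $C=\langle\tau\rangle$ to $S^n=\bR^n\cup\{\infty\}$. It preserves orientation because $p$ is odd. Let $F=S^n-U$ be the fixed set, and let $t\in H^1(U/C;\bF_p)$ classify the covering $U\to U/C$. We will show that $t$ lifts to an integral class.

\subsubsection{Mod $p$ linking numbers}

The Cartan--Leray spectral sequence of $U\to U/C$ with $\bF_p$-coefficients has two rows, each a copy of $H^*(C;\bF_p)$. If the generator of $H^1(U;\bF_p)$ survived, the sequence would degenerate, and the manifold $U/C$ would have cohomology in all degrees. So it does not survive, and $t$ is a basis of $H^1(U/C;\bF_p)$. Put
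$$A=H_1(U/C;\bZ)\cong H^{n-1}_c(U/C;\bZ).$$
Then $t$ induces an isomorphism $A/pA\cong\bF_p$.

Let $\delta:H^d(F;\bZ)\to A$ be the coboundary of the pair $(S^n/C,F)$. Its composite with the pullback to $H^{n-1}_c(U;\bZ)\cong H_1(U;\bZ)$ is the coboundary of the pair $(S^n,F)$, which is an isomorphism. So $\delta$ is split injective, and its source mod $p$ is $H_1(U;\bF_p)=\bF_p$. It follows that
\begin{equation}
\label{eq:tdelta}
t\circ\delta\neq0.
\end{equation}

\subsubsection{An integral degree on the fixed set}

By Newman's theorem $F$ has empty interior, so $\dim F\leq d+1\leq 2d-2$. In this range the set $\pi^d(F)$ of homotopy classes of maps $F\to S^d$ is an abelian group \cite{Sp}. Any two classes have the form $q_1g$ and $q_2g$ for some $g:F\to S^d\vee S^d$, and their sum is $\nabla g$. Let $\iota$ generate $H^d(S^d;\bZ)$. Since $\dim F\leq d+1$, the homomorphism
$$\pi^d(F)\to H^d(F;\bZ),\qquad f\mapsto f^*\iota,$$
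is onto and its kernel is killed by $2$. For polyhedra this is the classification theorem of Hopf and Steenrod, and the general case follows by continuity \cite{Sp}.

A map $f:F\to S^d$ extends to a neighborhood of $F$ in $S^n/C$. By transversality in $U/C$, the preimage of this neighborhood contains a compact $C$-manifold $N$ with $F$ in its interior. We get an invariant extension $g:N\to S^d$, and we put $\lambda(f)=\lambda(N,g)$.

Extensions of homotopic maps are invariantly homotopic on a smaller neighborhood of $F$. So by Proposition \ref{prop:lambda}(1), $\lambda$ is well defined on $\pi^d(F)$. Maps to $S^d\vee S^d$ extend in the same way, so by Proposition \ref{prop:lambda}(3) it is a homomorphism. It kills torsion, and therefore descends to a homomorphism
$$\lambda:H^d(F;\bZ)\to\bZ.$$

\begin{lemma}
The homomorphism $\lambda$ is not zero.
\end{lemma}

\begin{proof}
By \eqref{eq:tdelta} there is a map $f$ with $t(\delta f^*\iota)\neq0$. Choose $N$ and $g$ as above. The class $\delta f^*\iota\in H_1(U/C;\bZ)$ is represented by $\pm g^*\iota\cap[\partial N/C]$. Hence
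\begin{equation}
\label{eq:number}
\langle t\cup g^*\iota,[\partial N/C]\rangle\neq0 .
\end{equation}
We have $\Omega_{d+1}(S^d\times BC)=\Omega_{d+1}(BC)\oplus\Omega_1(BC)$. The first summand consists of the classes with constant map to $S^d$. The second is cyclic of order $p$, generated by $(\partial D\times S^d,\pr)$. Choose $a$ with $0\leq a<p$ such that the boundary of
$$(N_1,g_1)=(N,g)\sqcup a\,(D\times S^d,\pr)$$
lies in the first summand. The characteristic number in \eqref{eq:number} vanishes on that summand, so $a\neq0$.

Now $(\partial N_1,g_1)$ is freely bordant over $S^d$ to $(\partial N_1,\mathrm{const})$. Proposition \ref{prop:lambda}(1) and (2), applied to $(N_1,g_1)\sqcup(-N_1,\mathrm{const})$, show that $\nu$ divides $\lambda(N_1,g_1)$. By part (4) of that Proposition, this says that
$$\lambda(f)\pm a\kappa(p-2)\frac{\nu}{p}\equiv0\pmod{\nu}.$$
Since $a\kappa(p-2)$ is prime to $p$, we get $\lambda(f)\neq0$.
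\end{proof}

As $H^d(F;\bZ)$ is a direct summand of $A$, there is a nonzero homomorphism $A\to\bZ$, and hence a surjective one. Its reduction mod $p$ is a nonzero multiple of $t$, because $A/pA\cong\bF_p$. So $t$ lifts to $H^1(U/C;\bZ)$. Represent a lift by a map $U/C\to S^1$. The covering $U\to U/C$ is then the pullback of the covering $z\mapsto z^p$ of the circle, and the map between total spaces is the required $\psi$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{Existence}

If $\omega(m)\geq3$, write $m=m_1m_2m_3$ with the $m_i\geq2$ pairwise coprime. Theorem \ref{thm:cell} gives an invariant copy of $\bR^5$ in $S^5$. A diagonal matrix whose entries are primitive $m_i$th roots of unity has no fixed point on the sphere. It has period $m$ on every nonempty invariant open subset.

If $\omega(m)=2$, write $m=m_1m_2$ with coprime factors $m_i\geq2$. The same argument with $(m_1,m_1,m_2,m_2)$ gives an example on $\bR^7$, and so recovers Theorem \ref{thm:hkms}. In both cases, products with an identity map give examples in all higher dimensions.

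\subsubsection{Nonexistence}

We use the following classical facts; see \cite[Chapters I, III, V]{Bo} and \cite[Chapter V]{Br}.
\begin{enumerate}
\item Let $\ell$ be a prime. The fixed set of a nontrivial finite $\ell$-group of homeomorphisms of $\bR^n$ is an orientable $\bF_\ell$-cohomology manifold of dimension less than $n$, with the $\bF_\ell$-cohomology of a point. In particular it is nonempty, connected and locally connected. If $\ell$ is odd, its codimension is even.
\item A second countable cohomology manifold of dimension at most two is a topological manifold.
\item A nonempty closed subset of a connected cohomology manifold that is itself a cohomology manifold of the same dimension is the whole space.
\end{enumerate}

Let $G$ be a cyclic group of order $m$ of homeomorphisms of $\bR^n$. Suppose that $G$ has no fixed point. By Theorem \ref{thm:smith} we have $\omega(m)\geq2$, so some odd prime $p$ divides $m$. Let $P$ be the Sylow $p$-subgroup of $G$, and let $F$ be its fixed set.

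If $F$ has dimension at most two, then by (1) and (2) it is a point, a line or a plane. A generator of $G$ acts periodically on $F$, and so has a fixed point there (see \cite{CK} for the plane). Therefore $F$ has dimension at least three. Its codimension is positive and even, so $n\geq5$.

It remains to exclude the case where $n\leq6$ and $G=P\times Q$, with $Q$ a nontrivial $q$-group for a prime $q\neq p$. In this case $F$ has codimension two. Let $\tau\in P$ have order $p$. By (1) and (3), the fixed set of $\tau$ is also $F$. By Poincar\'e and Alexander duality, $U=\bR^n-F$ has the $\bF_p$-homology of a circle. Let $\psi:U\to S^1$ be the map of Theorem \ref{thm:angle}.

Let $E$ be the fixed set of $Q$. It is $\tau$-invariant, and it lies in $U$ because $G$ has no fixed point. It is nonempty, connected, locally connected, locally compact and metrizable, hence path connected and locally path connected. Since $H^1(E;\bF_q)=0$, the group $H^1(E;\bZ)=[E,S^1]$ is $q$-divisible. So the degree of $\psi$ on any loop in $E$ is divisible by every power of $q$, and is therefore zero.

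Thus $\psi|_E=e^{2\pi i\theta}$ for a continuous function $\theta:E\to\bR$. The function $\theta(\tau x)-\theta(x)$ takes values in $\frac1p+\bZ$, so it is a nonzero constant. But its sum over an orbit of $\tau$ is zero. This contradiction completes the proof. \qed

\end{document}
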